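\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathrm{C}^*}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\lr}[1]{\langle#1\rangle}

\title[$\Z$-stability of tensor products]{On $\Z$-stability of tensor products of simple $\C$-algebras}
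\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the tensor product of two separable simple nuclear non-elementary $\C$-algebras of stable rank one is $\Z$-stable, provided that one of them is unital. The rank hypothesis cannot be dropped: there is a simple monotracial AH algebra with no $\Z$-stable finite tensor power.
\end{abstract}

\section*{Introduction}

Tensorial absorption of the Jiang--Su algebra $\Z$ separates the simple nuclear $\C$-algebras within reach of classification from the others. It can fail for algebras which are well behaved in other respects. The examples of Villadsen \cite{Vi98}, Toms \cite{To08} and Giol--Kerr \cite{GK} are not $\Z$-stable, although they all have stable rank one (see \cite{EHT, LN}).

Taking tensor products tends to remove such pathologies. Kirchberg showed that a tensor product of two simple non-elementary $\C$-algebras is purely infinite as soon as one factor is not stably finite \cite[Theorem 4.1.10]{Ro02}. Infinite tensor powers were studied by Dadarlat and Toms \cite{DT}, and by a recent result they are $\Z$-stable for all separable unital $\C$-algebras without characters \cite{OAI-KR}. For two finite factors, Elliott and Niu proved $\Z$-stability when both come from minimal homeomorphisms of infinite compact metric spaces, whatever their mean dimension \cite{EN}. Their proof estimates the dimensions of subhomogeneous models, and so depends on how the factors are presented. This leaves the question of whether the tensor product of two separable simple nuclear non-elementary $\C$-algebras is always $\Z$-stable (see \cite{STW} for the surrounding problems).

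We show that the answer is negative in general, and positive in the presence of stable rank one or real rank zero. Our main result needs neither an inductive limit structure nor the UCT.

\begin{introthm}\label{thm:A}
Let $A$ and $B$ be separable simple nuclear non-elementary $\C$-algebras with $A$ unital. Suppose that each of them has stable rank one or real rank zero. Then $A\otimes B$ is $\Z$-stable.
\end{introthm}

We reach $\Z$-stability through tracial $\Z$-stability. This notion is due to Hirshberg and Orovitz \cite{HO}, and it was extended to non-unital algebras in \cite{AGJP, CLS}. It asks for approximately central order zero maps from matrix algebras whose defect is small in the Cuntz semigroup. Castillejos, Li and Szab\'o proved that it is equivalent to $\Z$-stability for all separable simple nuclear $\C$-algebras. They also showed that it passes from one factor to a tensor product \cite[Proposition 2.7]{CLS}. We adapt their argument to a situation in which \emph{neither} factor is tracially $\Z$-stable.

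\begin{introthm}\label{thm:B}
Let $A$ and $B$ be separable simple non-elementary $\C$-algebras, and suppose that $A$ is exact and uniformly McDuff. Assume that
\begin{enumerate}[(i)]
\item $B$ has stable rank one or real rank zero, or
\item $A$ is unital and has finite radius of comparison.
\end{enumerate}
Then $A\otimes B$ is tracially $\Z$-stable. If $A$ and $B$ are nuclear, then $A\otimes B$ is $\Z$-stable.
\end{introthm}

The first factor supplies the order zero maps, but their defect is only small in trace. Thus we know a Cuntz comparison for some large multiple of the defect, with no control on the multiplicity. In case (i), we move this multiplicity across the tensor sign and absorb it in the second factor, as R\o rdam did when that factor is a UHF algebra or $\Z$ \cite{Ro92, Ro04}. For this, a fixed element of $\Cu(B)$ must be divisible by every integer up to a \emph{fixed} multiplicative error. The main technical step is to obtain such divisibility from stable rank one, without assuming any comparison.

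The uniform McDuff property alone is not enough, and adding finitely many further factors need not help.

\begin{introthm}\label{thm:C}
For every $k\in\N\cup\{\infty\}$ there is a simple unital monotracial AH algebra $V$ such that, for $j\in\N$, the tensor power $V^{\otimes j}$ is $\Z$-stable if and only if $j>k$.
\end{introthm}

\subsection*{Structure of the paper}
Section 1 collects the results that we quote. In Section 2 we introduce coarse divisibility and derive it from stable rank one. Theorem \ref{thm:B} is proved in Section 3 and Theorem \ref{thm:C} in Section 4. Section 5 contains the proof of Theorem \ref{thm:A} and an application to crossed products.

\begin{remark*}
To pass from Theorem \ref{thm:B} to Theorem \ref{thm:A} we use one result from the recent preprint \cite{OAI-G}, recorded as Theorem \ref{thm:gamma}. Theorems \ref{thm:B} and \ref{thm:C} do not depend on it. The algebras in Theorem \ref{thm:C} come from Villadsen's second construction \cite{Vi99}. Only the choice of dimensions and the computation for tensor powers are added here.
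\end{remark*}

\section{Preliminaries}

\subsection{Notation}
All tensor products are minimal. We write $\K$ for the compact operators on $\ell^2(\N)$. A simple $\C$-algebra is \emph{elementary} if it is isomorphic to the compact operators on some Hilbert space. We write $D^+$ for the result of adjoining a new unit to $D$. Thus $D$ has stable rank one when the invertible elements are dense in $D^+$. This property passes to $D\otimes\K$ and to hereditary subalgebras.

We let $A_c$ be the set of contractions of the form $(x-\eta)_+$, where $x\in A_+$ and $\eta>0$. It lies in the Pedersen ideal and contains an approximate unit. The tracial states on $A$ form the set $T(A)$, and the lower semicontinuous traces form the cone $T^+(A)$. If $A$ is simple, every trace other than the trivial traces $0$ and $\infty$ is faithful and densely finite. We fix a free ultrafilter $\omega$ on $\N$.

For a linear map $\varphi\colon M_n\to A$ and a finite set $\mathfrak F\subseteq A$, the inequality $\|[\varphi,\mathfrak F]\|<\epsilon$ means that $\|[\varphi(x),y]\|<\epsilon$ for all contractions $x\in M_n$ and all $y\in\mathfrak F$. Order zero maps are always completely positive and contractive.

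\subsection{The Cuntz semigroup}
We refer to \cite{APT} for background. The class of $a\in(A\otimes\K)_+$ in $\Cu(A)$ is $\lr a$, and $d_\tau$ is the dimension function of $\tau\in T^+(A)$. The relation $x\ll\lr a$ holds precisely when $x\leq\lr{(a-\epsilon)_+}$ for some $\epsilon>0$. Every element is the supremum of a $\ll$-increasing sequence, and addition preserves $\ll$ and such suprema.

We will use two elementary facts. If $\|a-b\|<\epsilon$ for positive $a$ and $b$, then $(a-\epsilon)_+\precsim b$. If $s\leq t$ are self-adjoint, then $s_+\precsim t_+$. We also need the following.

\begin{enumerate}[(C1)]
\item If $A$ is simple, then $\Cu(A)$ has a largest element $\infty$, and $\infty=\sup_n nx$ for every $x\neq0$. In particular, each $y\ll\infty$ lies below a multiple of $x$. This applies to $y=\lr e$ for $e\in A_c$. If $A$ is also non-elementary, then for $x\ne0$ and $n\in\N$ there is $c\neq0$ with $nc\leq x$ \cite[Proposition 4.10]{KR}.

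\item If $x'\ll x\leq u$, then there is $z$ with $x'+z\leq u\leq x+z$ \cite[Lemma 7.1]{RW}.

\item Let $A$ be exact and suppose that $d_\tau(x)\leq d_\tau(y)$ for all $\tau\in T^+(A)$. Then for each $x'\ll x$ there is $p\in\N$ with $px'\leq 2py$. This is \cite[Proposition 2.2.6]{Rob}, combined with the fact that all functionals on $\Cu(A)$ come from traces (\cite[Proposition 4.2]{ERS} and \cite[Remark 2.29(i)]{BK}).

\item Let $A$ be separable with stable rank one. If $x+z\leq y+z'$ and $z'\ll z$, then $x\leq y$ \cite[Theorem 4.3]{RW}. Moreover, any two elements of $\Cu(A)$ have an infimum, and $(x\wedge y)+z=(x+z)\wedge(y+z)$ \cite[Theorem 3.8]{APRT}. Consequently,
\begin{equation}\label{eq:inf}
2(x\wedge y)+z=(2x+z)\wedge(x+y+z)\wedge(2y+z).
\end{equation}

\item The formula $\lr a\otimes\lr b=\lr{a\otimes b}$ defines a map from $\Cu(A)\times\Cu(B)$ to $\Cu(A\otimes B)$ which is additive and order preserving in each variable. In particular, $(nx)\otimes y=x\otimes(ny)$.
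\end{enumerate}

A simple unital exact $\C$-algebra $A$ with $T(A)\ne\emptyset$ has \emph{finite radius of comparison} \cite{To06} if there is $\rho\in\N$ with the following property. Whenever $a$ and $b$ are positive matrices over $A$ with $d_\tau(a)+\rho<d_\tau(b)$ for all $\tau\in T(A)$, one has $a\precsim b$.

\subsection{Tracial $\Z$-stability}

\begin{definition}[\cite{HO, AGJP, CLS}]\label{def:tZ}
A simple $\C$-algebra $A\neq\mathbb C$ is \emph{tracially $\Z$-stable} if, given a finite set $\mathfrak F\subseteq A$, $\epsilon>0$, $n\in\N$ and non-zero $g,h\in A_+$, one can find an order zero map $\varphi\colon M_n\to A$ with
\[
\|[\varphi,\mathfrak F]\|<\epsilon\qquad\text{and}\qquad\big(h(1-\varphi(1))h-\epsilon\big)_+\precsim g.
\]
\end{definition}

It is enough to let $h$ run through a set which contains an approximate unit of contractions \cite[Lemma 2.4]{CLS}.

\begin{theorem}[{\cite[Theorems 3.2 and 4.7]{CLS}}]\label{thm:CLS}
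A simple tracially $\Z$-stable $\C$-algebra has strict comparison. If it is also separable and nuclear, then it is $\Z$-stable.
\end{theorem}

\subsection{The uniform McDuff property}
Let $A$ be separable and simple with a non-trivial trace, and let $A_\omega$ be its norm ultrapower. A sequence $(\tau_i)$ in $T^+(A)$ defines a \emph{generalised limit trace} on $A_\omega$ by
\[
\tau((a_i)_i)=\sup_{\eta>0}\lim_{i\to\omega}\tau_i((a_i-\eta)_+).
\]
Following \cite[Definition 1.4]{CLS}, we call $A$ \emph{uniformly McDuff} if for each $n$ there is an order zero map $\psi\colon M_n\to A_\omega\cap A'$ such that
\begin{equation}\label{eq:large}
\tau(a\psi(1))=\tau(a)
\end{equation}
for all positive $a$ in the Pedersen ideal of $A$ and all generalised limit traces $\tau$ with $\tau(a)<\infty$. In \cite{CLS} the map takes values in a quotient of $A_\omega\cap A'$. This makes no difference, because order zero maps on $M_n$ lift along surjections. For the same reason, $\psi$ is induced by a sequence of order zero maps $\psi_i\colon M_n\to A$.

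For separable simple unital nuclear non-elementary $\C$-algebras with $T(A)\neq\emptyset$, this property is equivalent to uniform property $\Gamma$ \cite[Theorem 4.6]{CETW}. It holds for such algebras when the tracial state is unique \cite{MS}.

\section{Coarse divisibility}

The following condition is all that we will need from the second factor. It is a linear bound on divisibility numbers of the kind studied by Robert and R\o rdam \cite{RR}.

\begin{definition}\label{def:coarse}
A simple $\C$-algebra $B$ is \emph{coarsely divisible} if there are non-zero $v,w\in\Cu(B)$ with $w\ll\infty$ such that, for every $M\in\N$, some $y\in\Cu(B)$ satisfies
\[
v\leq My\leq w.
\]
\end{definition}

\begin{proposition}\label{prop:rr0}
Every simple non-elementary $\C$-algebra $B$ of real rank zero is coarsely divisible.
\end{proposition}

\begin{proof}
Fix a non-zero projection $p\in B$ and let $M\in\N$. The corner $pBp$ has real rank zero and no finite-dimensional representations. By \cite{PR}, it receives a unital $^*$-homomorphism from some $M_{n_1}\oplus\dots\oplus M_{n_r}$ with all $n_i\geq M$. Hence $\lr p=\sum_i n_iy_i$ for suitable $y_i\in\Cu(B)$. The element $y=\sum_i\lceil n_i/M\rceil y_i$ satisfies $\lr p\leq My\leq2\lr p$.
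\end{proof}

In stable rank one there may be no projections, so we look for a substitute. We start from a version of the classical fact that a Jacobi matrix with non-zero off-diagonal entries has simple eigenvalues.

\begin{lemma}\label{lem:jacobi}
Let $D$ have stable rank one, let $m\geq2$, and let $e\in M_m(D^+)$ be the last diagonal matrix unit. Every self-adjoint element of $M_m(D^+)$ is a norm limit of self-adjoint elements $h$ with the following property: there is $\sigma>0$ such that
\[
g(h)\precsim e\,g(h)^2e\qquad\text{for all } g\in C_0(-\sigma,\sigma)_+.
\]
\end{lemma}

\begin{proof}
For a self-adjoint matrix $h=(h_{ij})$ and $1\leq l\leq m-1$, put
\[
S_l=(h_{i+1,j})_{1\leq i,j\leq l}\in M_l(D^+).
\]
We make $S_1,\dots,S_{m-1}$ invertible in turn by small self-adjoint perturbations of $h$. Suppose that $S_{l-1}$ is invertible, which is no condition if $l=1$. For $d\in D^+$, add $d$ to $h_{l+1,l}$ and $d^*$ to $h_{l,l+1}$. The first of these entries is the lower right entry of $S_l$, and the second does not occur in $S_l$. So $S_{l-1}$ is unchanged, while its Schur complement in $S_l$ is changed by $d$. Since the invertibles are dense in $D^+$, an arbitrarily small $d$ makes this Schur complement invertible, and with it $S_l$.

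We may therefore assume that $S=S_{m-1}$ is invertible. Let $J$ be the $m\times(m-1)$ matrix which includes the first $m-1$ coordinates. Let $P$ be the $(m-1)\times m$ matrix which selects the last $m-1$ coordinates. Then $S=PhJ$ and $JJ^*=1-e$. With $X=JS^{-1}P$ we get $Xh(1-e)=1-e$, that is,
\[
1-Xh=(1-Xh)e.
\]
Put $\sigma=1/(2\|X\|)$. Let $h_\sigma$ be obtained from $h$ by applying the function $t\mapsto\max(-\sigma,\min(t,\sigma))$. Then $1-Xh_\sigma$ is invertible. For $g\in C_0(-\sigma,\sigma)_+$ we have $hg(h)=h_\sigma g(h)$, and so
\[
g(h)=Ze\,g(h),\qquad\text{where } Z=(1-Xh_\sigma)^{-1}(1-Xh).
\]
It follows that $g(h)^2\leq\|Z\|^2g(h)eg(h)$. Finally, $g(h)eg(h)\sim e\,g(h)^2e$.
\end{proof}

A projection gives a class $z$ with $z\ll z$. The next lemma produces classes which have this property up to an arbitrarily small error.

\begin{lemma}\label{lem:interp}
Let $B$ be simple with stable rank one, and let $x',x,c\in\Cu(B)$ satisfy $x'\ll x$ and $c\neq0$. Then there are $z',z\in\Cu(B)$ such that
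\[
x'\leq z'\ll z\leq x\qquad\text{and}\qquad z\leq z'+c.
\]
\end{lemma}

\begin{proof}
Let $D\subseteq B\otimes\K$ be the hereditary subalgebra generated by a representative of $c$. It has stable rank one, and its positive elements have class at most $c$.

Write $x=\lr{b_0}$ and choose $\epsilon>0$ with $x'\leq\lr{(b_0-2\epsilon)_+}$. By (C1), $\lr{(b_0-\epsilon/2)_+}\leq mc$ for some $m\geq2$. By \cite[Proposition 2.4]{Ro92} there is an element $t$ with $t^*t=(b_0-\epsilon)_+$ and $b:=tt^*\in M_m(D)$. Thus
\[
x'\leq\lr{(b-\epsilon)_+}\qquad\text{and}\qquad\lr b\leq x.
\]
Use Lemma \ref{lem:jacobi} to find $h\in M_m(D^+)$ with $\|h-(b-\epsilon/2)\|<\epsilon/4$, together with a constant $\sigma$, which we may take smaller than $\epsilon/4$. The image of $h$ in $M_m(\mathbb C)$ has spectrum below $-\epsilon/4$. Hence $f(h)\in M_m(D)$ whenever $f$ vanishes on $(-\infty,-\sigma]$. Put
\[
z'=\lr{(h-\sigma/3)_+}\qquad\text{and}\qquad z=\lr{(h+\sigma/3)_+}.
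\]
Then $z'\ll z$. The inequalities $b-\epsilon\leq h-\sigma/3$ and $h+\sigma/3\leq b$ give $x'\leq z'$ and $z\leq x$. Here and below we use that Cuntz subequivalence in $M_m(D^+)$ between elements of the ideal $M_m(D)$ already holds in that ideal.

Take $g\in C_0(-\sigma,\sigma)_+$ strictly positive on $[-\sigma/2,\sigma/2]$. Functional calculus gives $z\leq z'+\lr{g(h)}$. Since $e\,g(h)^2e$ belongs to $eM_m(D)e\cong D$, Lemma \ref{lem:jacobi} shows that $\lr{g(h)}\leq c$.
\end{proof}

We can now divide by two. It is essential that the error is additive, since this allows us to iterate.

\begin{lemma}\label{lem:half}
Let $B$ be separable and simple with stable rank one, and let $x',x,c\in\Cu(B)$ satisfy $x'\ll x$ and $c\neq0$. Then there is $y\in\Cu(B)$ with $2y\leq x$ and $x'\leq2y+3c$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:interp}, there are $u',u$ with $x'\leq u'\ll u\leq x$ and $u\leq u'+c$. For $k\in\N$, consider the statement
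\begin{equation}\label{eq:Pk}
\text{there is $y\in\Cu(B)$ with $2y\leq u\leq2y+kc$.}
\end{equation}
It holds for large $k$ with $y=0$, because $u'$ lies below a multiple of $c$. We want it for $k=3$. So we assume that $y$ witnesses \eqref{eq:Pk} for some $k\geq4$, and we find a witness for $k-1$.

Put $w=(y+c)\wedge u$. By \eqref{eq:inf},
\[
2w+(k-2)c=(2y+kc)\wedge\big(y+u+(k-1)c\big)\wedge\big(2u+(k-2)c\big)\geq u.
\]
As $u'\ll u$, there is $w_0\ll w$ with $u'\leq2w_0+(k-2)c$. A second application of Lemma \ref{lem:interp} gives $w_0\leq w_1\ll w_2\leq w$ with $w_2\leq w_1+c$. Note that
\begin{equation}\label{eq:t1}
u\leq u'+c\leq2w_1+(k-1)c.
\end{equation}
Since $w_2\leq u$, (C2) provides $z$ with $w_1+z\leq u\leq w_2+z$. In particular,
\begin{equation}\label{eq:t2}
u\leq w_1+z+c.
\end{equation}
Using $w_2\leq y+c$ and $2y\leq u\leq u'+c$, we also have
\[
u+u\leq2w_2+2z\leq2y+2c+2z\leq(2z+3c)+u'.
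\]
By the cancellation property in (C4), this implies
\begin{equation}\label{eq:t3}
u\leq2z+3c.
\end{equation}
Now set $y_1=w_1\wedge z$. Then $2y_1\leq w_1+z\leq u$. Since $k-1\geq3$, formula \eqref{eq:inf} together with \eqref{eq:t1}, \eqref{eq:t2} and \eqref{eq:t3} gives $u\leq2y_1+(k-1)c$.
\end{proof}

\begin{theorem}\label{thm:sr1}
Every separable simple non-elementary $\C$-algebra $B$ of stable rank one is coarsely divisible.
\end{theorem}

\begin{proof}
We first claim that, for $l\geq0$, $x'\ll x$ and $c\neq0$, there is $y$ with
\begin{equation}\label{eq:iter}
2^ly\leq x\qquad\text{and}\qquad x'\leq2^ly+3(2^l-1)c.
\end{equation}
For $l=0$ take $y=x$. Assume the claim for $l$. Choose $x'\ll x''\ll x$, and let $y$ satisfy \eqref{eq:iter} with $x''$ in place of $x'$. There is $y'\ll y$ such that $x'\leq2^ly'+3(2^l-1)c$. Lemma \ref{lem:half} gives $t$ with $2t\leq y$ and $y'\leq2t+3c$. This $t$ satisfies \eqref{eq:iter} for $l+1$, which proves the claim.

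Fix $0\neq v\ll x\ll\infty$. Given $M\in\N$, choose $l$ with $M\leq2^l<2M$. By (C1) there is $c\neq0$ with $3\cdot2^lc\leq x$. Let $y$ satisfy \eqref{eq:iter} for $x'=v$, and put $t=y+3c$. Then $v\leq2^lt\leq2x$, whence
\[
v\leq M(2t)\leq4x.
\]
So Definition \ref{def:coarse} holds with $w=4x$.
\end{proof}

\section{Tracial $\Z$-stability}

We first isolate what has to be checked in a tensor product. The proof follows that of \cite[Proposition 2.7]{CLS}. The difference is that the defect is only required to be small after tensoring.

\begin{lemma}\label{lem:criterion}
Let $A$ and $B$ be simple $\C$-algebras with $A\neq\mathbb C$. Suppose that for every finite set $\mathfrak F\subseteq A$, $\epsilon>0$, $n\in\N$, $e\in A_c$, $f\in B_c$, and all non-zero $a\in A_+$ and $b\in B_+$, there is an order zero map $\psi\colon M_n\to A$ such that $\|[\psi,\mathfrak F]\|<\epsilon$ and
\begin{equation}\label{eq:crit}
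\lr r\otimes\lr f\leq\lr a\otimes\lr b,\qquad\text{where } r=\big(e(1-\psi(1))e-\epsilon\big)_+.
\end{equation}
Then $A\otimes B$ is tracially $\Z$-stable.
\end{lemma}

\begin{proof}
The algebra $A\otimes B$ is simple. In Definition \ref{def:tZ} we may take $h=e\otimes f$ with $e\in A_c$ and $f\in B_c$. We may also assume that the finite set consists of the tensors $x\otimes y$, where $x$ and $y$ run through finite sets of contractions $\mathfrak F\subseteq A$ and $\mathfrak G\subseteq B$. Given a non-zero $g\in(A\otimes B)_+$, Kirchberg's slice lemma \cite[Lemma 4.1.9]{Ro02} provides non-zero positive $a$ and $b$ with $a\otimes b\precsim g$.

Let $\psi$ be as in the hypothesis. Choose a positive contraction $s\in B$ with $\|f(1-s)f\|<\epsilon$ and $\|[s,y]\|<\epsilon$ for all $y\in\mathfrak G$. The order zero map $\varphi=\psi(\cdot)\otimes s$ commutes with the given tensors up to $2\epsilon$. Furthermore,
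\[
h(1-\varphi(1))h=e(1-\psi(1))e\otimes f^2+e\psi(1)e\otimes f(1-s)f
\]
has distance less than $2\epsilon$ from $r\otimes f^2$. Therefore
\[
\big(h(1-\varphi(1))h-2\epsilon\big)_+\precsim r\otimes f^2\precsim a\otimes b\precsim g.\qedhere
\]
\end{proof}

The uniform McDuff property makes the defect small in rank.

\begin{lemma}\label{lem:defect}
Let $A$ be separable, simple and uniformly McDuff. Let $\mathfrak F\subseteq A$ be finite, $\epsilon,\delta>0$, $n\in\N$, $e\in A_c$ and $0\neq c\in\Cu(A)$. Then there is an order zero map $\psi\colon M_n\to A$ such that $\|[\psi,\mathfrak F]\|<\epsilon$ and
\[
d_\tau\big((e(1-\psi(1))e-\epsilon)_+\big)\leq\delta\,d_\tau(c)\qquad\text{for all }\tau\in T^+(A).
\]
\end{lemma}

\begin{proof}
After decreasing $c$ we may assume that $c\ll\infty$. Then $0<d_\tau(c)<\infty$ for every non-trivial trace $\tau$. Choose $m$ with $\lr e\leq mc$. Let $(\psi_i)$ be a sequence of order zero maps inducing a map which satisfies \eqref{eq:large}, and put $x_i=e(1-\psi_i(1))e$. The commutator estimate holds for all $i$ in a set belonging to $\omega$.

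Suppose that the second estimate fails for all these $i$. It cannot fail at a trivial trace. So, after scaling, we find traces $\tau_i$ with
\[
d_{\tau_i}(c)=1\qquad\text{and}\qquad d_{\tau_i}((x_i-\epsilon)_+)>\delta.
\]
Let $\tau$ be the associated generalised limit trace. Since $\tau_i(e^2)\leq m$, we have $\tau(e^2)<\infty$. Hence \eqref{eq:large}, applied to $e^2$, gives $\tau((x_i)_i)=0$. On the other hand,
\[
\tau((x_i)_i)\geq\lim_{i\to\omega}\tau_i\big((x_i-\epsilon/2)_+\big)\geq\epsilon\delta/2,
\]
a contradiction.
\end{proof}

\begin{theorem}\label{thm:tracial}
Let $A$ be a separable simple exact $\C$-algebra which is uniformly McDuff, and let $B$ be a simple $\C$-algebra. Assume that
\begin{enumerate}[(i)]
\item $B$ is coarsely divisible, or
\item $A$ is unital with finite radius of comparison, and $B$ is non-elementary.
\end{enumerate}
Then $A\otimes B$ is tracially $\Z$-stable.
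\end{theorem}

\begin{proof}
The algebra $A$ is non-elementary, as otherwise its central sequences would act on it by scalars and \eqref{eq:large} would fail for $n=2$. Let $\mathfrak F,\epsilon,n,e,f,a,b$ be as in Lemma \ref{lem:criterion}. We have to arrange \eqref{eq:crit}.

(i) Let $v$ and $w$ be as in Definition \ref{def:coarse}. By (C1) there are $k\in\N$ and a non-zero $c\in\Cu(A)$ such that
\[
\lr f\leq kv,\qquad w\leq k\lr b\qquad\text{and}\qquad kc\leq\lr a.
\]
Apply Lemma \ref{lem:defect} with tolerance $\epsilon/2$ and $\delta=1/(2k)$. We obtain a map $\psi$ for which $r_0=(e(1-\psi(1))e-\epsilon/2)_+$ satisfies $2k\,d_\tau(r_0)\leq d_\tau(c)$ for all $\tau\in T^+(A)$. The element $r$ in \eqref{eq:crit} equals $(r_0-\epsilon/2)_+$, so $2k\lr r\ll2k\lr{r_0}$. By (C3) there is $p$ with $2kp\lr r\leq2pc$. With $M=2p$, this reads
\[
kM\lr r\leq Mc.
\]
We have no control over $M$, but $v$, $w$ and $k$ do not depend on it. Choose $y\in\Cu(B)$ with $v\leq My\leq w$. Then (C5) yields
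\begin{align*}
\lr r\otimes\lr f&\leq\lr r\otimes kMy=kM\lr r\otimes y\leq Mc\otimes y\\
&=c\otimes My\leq c\otimes k\lr b=kc\otimes\lr b\leq\lr a\otimes\lr b.
\end{align*}

(ii) Let $\rho\in\N$ witness the finite radius of comparison. By (C1) we can choose, in this order, $N\in\N$, a non-zero $y\in\Cu(B)$ and $m\in\N$ such that
\[
(\rho+2)\lr{1_A}\leq N\lr a,\qquad Ny\leq\lr b\qquad\text{and}\qquad\lr f\leq my.
\]
Apply Lemma \ref{lem:defect} with $c=\lr{1_A}$ and $\delta=1/m$. For $\tau\in T(A)$ we get $m\,d_\tau(r)+\rho\leq1+\rho<N d_\tau(a)$, and hence $m\lr r\leq N\lr a$. Therefore
\[
\lr r\otimes\lr f\leq m\lr r\otimes y\leq N\lr a\otimes y\leq\lr a\otimes\lr b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Combine Theorem \ref{thm:tracial} with Proposition \ref{prop:rr0} and Theorem \ref{thm:sr1}. The last assertion follows from Theorem \ref{thm:CLS}.
\end{proof}

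\section{Tensor powers}

This section proves Theorem \ref{thm:C}. Fix $k\in\N\cup\{\infty\}$. For $n\geq0$ put
\[
N_n=2^{\min(k,n)(n+1)+1},\qquad X_0=\CP^2,\qquad X_{n+1}=X_n\times\CP^{N_n}.
\]
Choose points $x_n\in X_n$ such that, for each $m$, the images in $X_m$ of the points $x_n$ with $n\geq m$ are dense. Let $\ell_n\in C(\CP^{N_n},M_{N_n+1})$ be the projection onto the tautological line bundle. After identifying $M_2\otimes\K\otimes M_{N_n+1}$ with $\K$, and $\K$ with a corner of $\K\otimes M_{N_n+1}$, we can define
\begin{gather*}
\phi_n\colon C(X_n,\K)\to C(X_{n+1},\K),\\
\phi_n(f)(x,z)=f(x)\oplus\big(f(x_n)\otimes\ell_n(z)\big).
\end{gather*}
Let $p_0$ be a constant projection of rank one and put $p_{n+1}=\phi_n(p_n)$. Then $p_n$ has rank $2^n$. We let $V$ be the inductive limit of the algebras $V_n=p_nC(X_n,\K)p_n$.

If $f\in V_m$ is non-zero, then for some $n\geq m$ its image in $V_n$ does not vanish at $x_n$. Its image in $V_{n+1}$ then vanishes nowhere. Thus $V$ is simple. The normalised trace of $\phi_n(f)(x,z)$ is the mean of the normalised traces of $f(x)$ and $f(x_n)$. So each connecting map halves the oscillation of the trace function, and $V$ has a unique tracial state.

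We identify projections in $C(X_n^j,\K)$ with vector bundles over $X_n^j$.

\begin{lemma}\label{lem:euler}
Let $E$ be a vector bundle of rank $\rho$ over $X_n^j$ with non-zero top Chern class. If $2^j\rho\leq N_n$, then $\phi_n^{\otimes j}(E)$ has rank $2^j\rho$ and non-zero top Chern class.
\end{lemma}

\begin{proof}
Let $L_1,\dots,L_j$ be the tautological line bundles on the $j$ new factors of $X_{n+1}^j$, and put $t_i=c_1(L_i)$. The integral cohomology of $X_n^j$ is torsion-free, and
\[
H^*(X_{n+1}^j)=H^*(X_n^j)[t_1,\dots,t_j]/(t_1^{N_n+1},\dots,t_j^{N_n+1}).
\]
For $S\subseteq\{1,\dots,j\}$, let $E_S$ be the pullback of $E$ under the map $X_{n+1}^j\to X_n^j$ which projects and then replaces the coordinates in $S$ by $x_n$. Then
\[
\phi_n^{\otimes j}(E)\cong\bigoplus_{S}\Big(E_S\otimes\bigotimes_{i\in S}L_i\Big).
\]
The Chern classes of $E_S$ lie in $H^*(X_n^j)$. For $S\neq\emptyset$, the top Chern class of the summand indexed by $S$ is therefore $(\sum_{i\in S}t_i)^\rho$ plus terms of lower degree in $t_1,\dots,t_j$. Consider the top Chern class of the whole sum. Its component of degree $(2^j-1)\rho$ in these variables is
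\[
c_\rho(E)\prod_{S\neq\emptyset}\Big(\sum_{i\in S}t_i\Big)^\rho.
\]
The product over $S$ is a non-zero integer polynomial of degree at most $N_n$, so this component is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $j\in\N$ with $j\leq k$. Over $X_j^j$, let $p$ be the trivial line bundle. Let $q=L\oplus L$, where $L$ is the pullback of the tautological bundle on one of the factors $\CP^2$. Then $c_2(q)\neq0$. For $n\geq j$ the image of $q$ over $X_n^j$ has rank $\rho_n=2^{j(n-j)+1}$, and $2^j\rho_n\leq N_n$. By Lemma \ref{lem:euler} and induction, all these images have non-zero top Chern class. So none of them has a nowhere vanishing section. In contrast, every image of $p$ contains a trivial line bundle, coming from the summands with $S=\emptyset$.

Subequivalence of projections in an inductive limit occurs at a finite stage. Hence $p$ is not subequivalent to $q$ in $V^{\otimes j}\otimes\K$. However, $\tau(q)=2\tau(p)>0$ for every tracial state $\tau$ on $V^{\otimes j}$. Thus strict comparison fails, and $V^{\otimes j}$ is not $\Z$-stable by \cite{Ro04}.

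Now let $j>k$, so that $k$ is finite. Then $\dim X_n^j=O(2^{kn})$, while the unit of $V_n^{\otimes j}$ has rank $2^{jn}$. So $V^{\otimes j}$ is a simple unital non-elementary AH algebra with slow dimension growth. Such algebras are $\Z$-stable \cite{To11, Wi12}.
\end{proof}

\begin{remark}
The algebra $V$ is uniformly McDuff, being nuclear and monotracial. For $k\geq2$, Theorem \ref{thm:tracial} therefore shows that $V$ is not coarsely divisible and that its radius of comparison is infinite.
\end{remark}

\section{$\Z$-stability}

It remains to remove the uniform McDuff hypothesis from Theorem \ref{thm:B}. For a unital $\C$-algebra $A$ with $T(A)\neq\emptyset$, let $A^\omega$ be the uniform tracial ultrapower. This is the quotient of $\ell^\infty(A)$ by the sequences with $\lim_{i\to\omega}\sup_{\tau\in T(A)}\tau(a_i^*a_i)=0$. It does not change if $A$ is replaced by its uniform tracial completion. The next result answers Problem XXI of \cite{STW}.

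\begin{theorem}[\cite{OAI-G}]\label{thm:gamma}
Let $A$ be a separable simple unital infinite-dimensional nuclear stably finite $\C$-algebra with $T(A)\neq\emptyset$. If $A^\omega$ has real rank zero, then $A$ has uniform property $\Gamma$.
\end{theorem}

In the case of stable rank one, the following lemma is due to Fu \cite{Fu}. We include a proof because Lemma \ref{lem:jacobi} gives a short one.

\begin{lemma}[{cf.\ \cite{Fu}}]\label{lem:Fu}
Let $A$ be simple, unital and non-elementary, with $T(A)\neq\emptyset$. If $A$ has stable rank one or real rank zero, then $A^\omega$ has real rank zero.
\end{lemma}

\begin{proof}
Real rank zero passes to $\ell^\infty(A)$ and to its quotients, so assume that $A$ has stable rank one. Let $a\in A$ be a self-adjoint contraction and let $i\in\N$. Choose $c\neq0$ with $ic\leq\lr1$, and let $D\subseteq A\otimes\K$ be the hereditary subalgebra generated by a representative of $c$. For some $m\geq2$, the unit of $A$ is equivalent to a projection $p\in M_m(D)$. We identify $A$ with $pM_m(D)p$.

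Use Lemma \ref{lem:jacobi} to find $h\in M_m(D^+)$ close to $a+3(1-p)$, with a constant $\sigma<1$. The spectral projection $q$ of $h$ for the interval $(-2,2)$ is close to $p$. So $uqu^*=p$ for a unitary $u\in M_m(D^+)$ close to $1$. Put $a'=uqhu^*\in A$. If the approximation is good enough, then $\|a-a'\|<1/i$. For $g\in C_0(-\sigma,\sigma)_+$ we have $g(a')=ug(h)u^*\in M_m(D)$, and hence $\lr{g(a')}\leq c$.

Let $\chi(t)=\max(-1,\min(2t/\sigma,1))$ and put $s=\chi(a')$. Then $s$ is a self-adjoint contraction, it commutes with $a'$, and $sa'\geq0$. Taking $g=1-\chi^2$ above, we see that $\tau(1-s^2)\leq1/i$ for all $\tau\in T(A)$.

Apply this to the $i$-th term of a sequence representing a self-adjoint contraction $x\in A^\omega$. We obtain a self-adjoint unitary $s\in A^\omega$ which commutes with $x$ and satisfies $sx\geq0$. Then $(x+\epsilon s)^2\geq\epsilon^2$ for all $\epsilon>0$. So $x$ is a limit of invertible self-adjoint elements.
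\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose first that $A$ is not stably finite. Then $A\otimes B$ is purely infinite by \cite[Theorem 4.1.10]{Ro02}. It satisfies Definition \ref{def:tZ} with $\varphi=0$, so it is $\Z$-stable by Theorem \ref{thm:CLS}.

If $A$ is stably finite, then it has a tracial state, since it is unital and nuclear. By Lemma \ref{lem:Fu} and Theorem \ref{thm:gamma}, $A$ has uniform property $\Gamma$. Hence it is uniformly McDuff by \cite[Theorem 4.6]{CETW}. Now Theorem \ref{thm:B}(i) applies.
\end{proof}

\begin{corollary}
The class of separable simple unital nuclear $\C$-algebras of stable rank one is closed under tensor products.
\end{corollary}

\begin{proof}
This is clear if one factor is a matrix algebra. Otherwise the tensor product is $\Z$-stable by Theorem \ref{thm:A}. It is finite, because it has a faithful tracial state. So it has stable rank one by \cite[Theorem 6.7]{Ro04}.
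\end{proof}

\begin{remark}
Our arguments leave two cases undecided. The first is Theorem \ref{thm:A} for two stably projectionless factors, where Theorem \ref{thm:B} applies only if one of them is known to be uniformly McDuff. The second is whether stable rank one of a single factor suffices, with no condition on the other.
\end{remark}

We close with an application which does not use Theorem \ref{thm:gamma}. Vaccaro proved that the crossed product of a free minimal action with the uniform Rokhlin property has uniform property $\Gamma$ \cite[Corollary 4.6]{Va}. This covers all free minimal actions of $\mathbb Z^d$. In contrast to \cite{EN}, the second factor below need not come from a dynamical system, and it may be non-unital or non-nuclear.

\begin{corollary}
Let a countably infinite amenable group $G$ act freely and minimally on a compact metrisable space $X$, with the uniform Rokhlin property. Let $B$ be a separable simple non-elementary $\C$-algebra of stable rank one or real rank zero. Then $(C(X)\rtimes G)\otimes B$ is tracially $\Z$-stable and has strict comparison. If $B$ is nuclear, then it is $\Z$-stable.
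\end{corollary}

\begin{proof}
The crossed product is separable, simple, unital, nuclear and non-elementary, and it has a tracial state. It is uniformly McDuff by \cite[Corollary 4.6]{Va} and \cite[Theorem 4.6]{CETW}. Apply Theorems \ref{thm:B} and \ref{thm:CLS}.
\end{proof}

\end{document}
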